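\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\begin{center}
{\bf On the inverse ODE/IM correspondence for arbitrary states}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We start from a solution of the $QQ$-system with the asymptotics of an integrable field theory and construct the differential equation from which it comes. No condition is imposed on the reality or on the quantum numbers of its zeros, so excited states are included. In the massive case we obtain a Lax pair and a globally meromorphic solution of the modified sinh-Gordon equation. We prove its behaviour at the origin and at infinity, and we prove that the given $Q$-functions are its connexion coefficients. In the conformal case we prove that, for every degree $2N>2$ and every non-resonant complex momentum, each solution of the quantum KdV $QQ$-system is the pair of spectral determinants of exactly one monster potential. Completeness of these potentials had been obtained only for large real momentum and at the free-fermion point.
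\end{abstract}

\section{Introduction}

The ODE/IM correspondence identifies the eigenvalues of Baxter's $Q$ operators with connexion coefficients of linear differential equations. In its conformal version \cite{DT,BLZ1} the vacuum of quantum KdV is described by an anharmonic oscillator. For the excited states Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ2} proposed
\be
-\psi''+V\psi=E\psi\,,\qquad V=x^{2N}+\frac{l(l+1)}{x^2}-2\frac{d^2}{dx^2}\ln\mathcal P(x^{2N+2})\,. \label{monster}
\ee
Here $\mathcal P$ is a monic polynomial with $\mathcal P(0)\neq0$, possibly with multiple roots, such that for every $E$ all solutions are meromorphic at the poles $x\neq0$ of $V$. These $V$ are the {\it monster potentials}. In the massive version \cite{GMN,LZ} one has instead a Lax pair, which we write in the gauge
\be
\partial_z\Phi=\left[\lambda(\sigma^++p\,\sigma^-)-\partial_z\eta\,\sigma^3\right]\Phi\,,\qquad
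\partial_{\bar z}\Phi=\lambda^{-1}\left[e^{2\eta}\sigma^-+\bar p\,e^{-2\eta}\sigma^+\right]\Phi\,. \label{lax}
\ee
Its compatibility condition is the modified sinh-Gordon equation
\be
\partial_z\partial_{\bar z}\eta=e^{2\eta}-p(z)\bar p(\bar z)e^{-2\eta}\,. \label{mshg}
\ee

The way from these equations to the $QQ$-system is well understood; see \cite{FR26} for a general polynomial $p$. The inverse question is whether every solution of the $QQ$-system arises in this way. Fioravanti and Rossi \cite{FR} approached it by turning the $TQ$ relation into a Marchenko-like equation, which is solved by the Fredholm series of \cite{LZ}. That series converges only for large enough $w=\int\sqrt p\,dz$. For $N>1$ it does not reach the point $z=0$, where the $Q$-functions have to be read off, and the behaviour of $\eta$ there is assumed in \cite{FR} by analogy with $N<1$. Their argument concerns the ground state and small moduli. Excited states are expected to correspond to singular $\eta$, as in the direct problem studied in \cite{BL}.

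In the conformal case a positive answer is the completeness conjecture of \cite{BLZ2}. Conti and Masoero \cite{CM} obtained it for $N>1$, real Bethe roots and large real momentum, conditionally on a technical conjecture. Masoero and Ruzza \cite{MR} proved it for the $QQ$-system at the free-fermion point $N=1$. Both proofs list the solutions on the two sides and compare the lists.

Here we construct the differential equation directly from the $Q$-functions. Theorem \ref{T1} gives $\eta$ on the whole complexified space, proves the behaviour at $z=0$ and recovers $Q_\pm$, with no restriction to the ground state or to small moduli. Theorem \ref{T2} proves completeness of the monster potentials for the $QQ$-system, for all $N>1$ and all non-resonant complex $l$.

There are two new ingredients. First, the $QQ$-system forces all Wronskians of $Q$-functions to be close to those of one fixed reference equation, and this allows us to pass the zeros of $p$. Second, in the conformal case the resulting data form a vector bundle on the projective plane, which forces the potential to be rational. The use of Wronskians attached to WKB lines comes from \cite{GMN}. The passage from a Birkhoff factorisation to a Lax pair is the standard one of \cite{Kr,DPW}.

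\section{From the $QQ$-system to a global Lax pair}

Throughout, $\lambda=e^\theta$, $\vartheta=\im\theta$ and $\tau=\pi+\pi/N$. Our datum is a pair of entire functions $Q_\pm$ obeying the universal $QQ$-system of \cite{FR}. For the vector $q$ with components $q_\pm(\theta)=e^{\mp l\theta}Q_\pm(\theta+i\tau/2)/\sqrt{\cos\pi l}$ this system reads
\be
q_+(\theta)q_-(\theta+i\pi)+q_-(\theta)q_+(\theta+i\pi)=-2\,. \label{QQ}
\ee
It is invariant under the rescaling $q_\pm\to c^{\pm1}q_\pm$. Put $q_k(\theta)=(\sigma^3)^kq(\theta-i\pi k)$ and $W_{ab}=\det(q_a,q_b)$. Then (\ref{QQ}) gives
\be
W_{k,k+1}=2(-1)^k\,,\qquad q_{k+1}-q_{k-1}=T_k\,q_k\,, \label{Wk}
\ee
where $T_k$ is entire and $iT_0(\theta)$ is the transfer matrix $T(\theta+i\tau/2)$ of \cite{FR}.

The model is selected by the asymptotics of $q$. We label them by $l$ and by a function $p$ on the universal cover $\Sigma$ of $\C^*$, in one of two cases:
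\begin{itemize}
\item[(a)] $p$ is any monic polynomial of degree $2N\geq1$ with simple zeros and $p(0)\neq0$, and $|\re l|<1/2$;
\item[(b)] $p=z^{2N}+c_0$ with real $N>1$ and $c_0>0$, and $l$ is {\it non-resonant}: $\pm(l+\frac12)\neq j+(N+1)m$ for all integers $j,m\geq0$.
\end{itemize}
It is convenient to state the asymptotics by means of the reference system
\be
\partial_z\Phi_0=\mathcal A_0\Phi_0\,,\qquad \mathcal A_0=\lambda(\sigma^++p\,\sigma^-)-\frac lz\,\sigma^3\,,\qquad \Phi_0=(1+O(\lambda z))\,z^{-l\sigma^3}. \label{ref}
\ee
Its Frobenius matrix $\Phi_0$ is unimodular, entire in $\lambda$ and {\it twisted}, meaning that $\Phi_0(-\lambda)=\sigma^3\Phi_0(\lambda)\sigma^3$.

Let $w=z^{N+1}/(N+1)+\dots$ be the termwise primitive of $\sqrt p$ at large $z\in\Sigma$. By the {\it end} $k$ we mean the far part of the sector $|(N+1)\arg z+\vartheta-k\pi|<\pi/2$. The solution of (\ref{ref}) which decays there is normalised by
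\be
\chi_k\simeq e^{-\lambda w_k}v_k\,,\qquad w_k=(-1)^kw\,,\qquad v_k=p^{-\sigma^3/4}\binom{1}{-(-1)^k}\,. \label{chi}
\ee
Define $q^0$ by $\chi_0=\Phi_0q^0$. Then $\chi_k=\Phi_0q^0_k$, and $q^0$ is an entire solution of (\ref{QQ}). Quantities built from it carry the superscript $0$.

We say that an entire solution $q$ of (\ref{QQ}) is {\it of type $p$} if, as $\re\theta\to+\infty$, it is $O(e^{C|\lambda|})$ in each horizontal strip and, for some $0<\delta<1$,
\be
q_\pm/q^0_\pm=1+O(\lambda^{-\delta})\quad\text{on all but countably many horizontal lines.} \label{type}
\ee
This fixes only the leading term of $q$, which is given in (\ref{bessel}) below. In case (b) we shall derive (\ref{type}) from the assumptions of \cite{FR}.

\begin{theorem}\label{T1}
Let $|\re l|<1/2$, and let $p,\bar p$ be as in {\rm (a)} or {\rm (b)}, with the same $N$. Suppose that $q$ is of type $p$ and that $\tilde q_\pm(\theta)=-\kappa^{\mp1}q_\mp(-\theta)$ is of type $\bar p$ for some $\kappa\neq0$. Then there are a function $e^{\eta}$ and a unimodular matrix $\Phi$, meromorphic in $(z,\bar z)\in\Sigma\times\Sigma$, with $\Phi$ holomorphic in $\lambda\in\C^*$, which satisfy {\rm (\ref{lax})} and {\rm (\ref{mshg})} and have the following properties.
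\begin{itemize}
\item[{\rm (i)}] As $z,\bar z\to0$ with bounded arguments, $e^\eta=\kappa\,(z\bar z)^l(1+o(1))$ and $z^{l\sigma^3}\Phi\to1$.
\item[{\rm (ii)}] As $z\to\infty$ with bounded argument and $\bar z=z^*$, $e^\eta=(p\bar p)^{1/4}(1+O(e^{-c|w|}))$ for some $c>0$. Moreover $\Xi=\Phi q$ is the Jost solution: in the end $0$,
\[
p^{\sigma^3/4}\,\Xi=e^{-\lambda w-\bar w/\lambda}\left[\binom{1}{-1}+O(e^{-c|w|})\right].
\]
\end{itemize}
In particular the $Q$-functions are recovered as $q_\pm=\lim_{z,\bar z\to0}z^{\pm l}\,\Xi_\pm$.
\end{theorem}

The Lax pair of \cite{FR} is obtained by setting $\hat\eta=\eta-\frac14\ln p\bar p$ and $\Psi=e^{\hat\eta\sigma^3/2}p^{\sigma^3/4}\Phi$. The rest of this section is the proof. Only section \ref{glob} uses $\tilde q$, or the restriction $|\re l|<1/2$ in case (b).

\subsection{The reference system}\label{wkb}

We measure vectors at $z$ by $\|v\|=|p^{\sigma^3/4}v|$, and matrices by the associated norm. In the variable $w$ and the gauge $p^{\sigma^3/4}$ the matrix of (\ref{ref}) is $\lambda\sigma^1+f\sigma^3$, with $f=(p'/4p-l/z)/\sqrt p$. The further gauge transformation $1+if\sigma^2/2\lambda$ reduces it to $\lambda\sigma^1+O((|f|^2+|\partial_wf|)/|\lambda|)$. Errors along a path are therefore controlled by
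\[
\mathcal V=|\lambda|^{-1}\Big(\sup|f|+\int|df|+\int|f|^2|dw|\Big)\,.
\]
Our paths avoid the zeros of $p$ and are straight, in $z$ or in $w$, near $0$ and $\infty$. On a fixed path away from the origin $\mathcal V=O(1/\lambda)$. It is $O(1/\lambda z)$ on a straight path which passes the origin at a distance of order $|z|\ll1$. It is $O(1/\lambda w)$ on a line of the $w$-plane which stays at a distance of order $|w|\gg1$.

A path is {\it progressive} for $\vartheta$ if $\re(e^{i\vartheta}dw)$ keeps a strict sign along it. For small $\mathcal V$, Gronwall's inequality and Volterra iteration give the usual Liouville--Green estimates \cite[Ch.~6]{Ol}. Along any path the norm of a solution grows at most by the factor $C\exp\int|\re\lambda\,dw|$. Along a progressive path coming from the end $k$,
\be
\|e^{\lambda w_k}\chi_k-v_k\|=O(\mathcal V)\,, \label{LG}
\ee
with $w_k$ and $v_k$ continued along the path. If a progressive path joins the ends $a$ and $b$, then $w_a+w_b$ is constant on it and $|\det(v_a,v_b)|=2$.

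We need two geometric facts.

\medskip\noindent
(G1) {\it From any point, including a zero of $p$ or the origin, all but countably many straight rays of the metric $|dw|$ run into an end without meeting a zero or the origin.}

Indeed $\Sigma\cup\{0\}$ is complete, simply connected and flat, with cone angle $3\pi$ at the zeros and infinite cone angle at $0$. By the Cartan--Hadamard theorem \cite[II.4.1]{BH} it is a CAT(0) space, so a straight segment is the unique shortest path between its extremities. Hence each cone point is hit by at most one ray, and the other rays tend to infinity. There a ray with $e^{i\vartheta}dw$ real has $(N+1)\arg z+\vartheta\to k\pi$ for some $k$.

\medskip\noindent
(G2) {\it For all but countably many $\vartheta$, the origin is joined to every end by a progressive path.}

In case (b) take the ray $(N+1)\arg z=k\pi-\vartheta$. On it $e^{i\vartheta}dw_k=|z|^N(1+c_0z^{-2N})^{1/2}d|z|$, which has positive real part unless the ray contains a zero. In case (a) exclude those $\vartheta$ for which a Stokes line $\re(e^{i\vartheta}dw)=0$ issuing from a zero meets another zero or the origin. The Stokes lines then cut the plane into strips and half-planes, with one half-plane for each end \cite[Ch.~3]{Fe}. The three regions around a zero are pairwise adjacent. So a shortest chain of regions from the origin to a given half-plane crosses each intermediate strip from side to side, and straight segments along this chain form the path.

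\medskip
Take a progressive path from the origin to the end $k$, and let $\lambda\to\infty$ with $t=\lambda z$ fixed. Then $\Phi_0\lambda^{-l\sigma^3}$ tends to the Frobenius matrix of the Bessel system in which $p$ is replaced by $p(0)$. By (\ref{LG}), $e^{\lambda w_k(0)}\chi_k$ tends to the decaying solution of that system. This solution is made of the Macdonald functions $K_{l\pm1/2}$, and its Frobenius coefficients are non-zero multiples of $\Gamma(\frac12\pm l)$. Thus
\be
q^0_{k,\pm}=C_{k,\pm}\,\lambda^{\mp l}e^{-\lambda w_k(0)}(1+o(1))\,,\qquad C_{k,\pm}\neq0\,, \label{bessel}
\ee
locally uniformly in $\vartheta$. The Gronwall bound also shows that $q^0=O(e^{C|\lambda|})$ in every strip.

\subsection{One modulus: the leading exponential is enough}

In case (b) the system (\ref{ref}) is invariant under $(z,\theta)\to(e^{i\pi/N}z,\theta-i\pi/N)$. This map multiplies $\Phi_0$ on the right by $e^{-i\pi l\sigma^3/N}$ and turns $\chi_{k+1}$ into $-i\chi_k$. So $q^0$ satisfies
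\be
q_\pm(\theta-i\tau)=\mp i\,e^{\pm i\pi l/N}q_\pm(\theta)\,, \label{qper}
\ee
which is the quasi-periodicity assumed in \cite{FR}. For $k=0$, formula (\ref{bessel}) holds in $|\vartheta|<\tau/2$, with $w_k(0)$ equal to
\[
w_*=-\int_0^\infty\big(\sqrt{z^{2N}+c_0}-z^N\big)\,dz\,.
\]
This is the constant called $w_0$ in \cite{FR}. It takes every negative value as $c_0$ varies.

\begin{lemma}\label{L1}
Let $N>1$ and $l\in\C$. Let $q$ be entire, satisfy {\rm (\ref{QQ})} and {\rm (\ref{qper})}, and be $O(e^{C|\lambda|})$ in each strip as $\re\theta\to+\infty$. Suppose that $\ln q_\pm=-w_*\lambda(1+o(1))$ in closed substrips of $|\vartheta|<\tau/2$. Then $q_-/q_+\sim C\lambda^{2l+2Nn}$ there, with $C\neq0$ and $n\in\Z$. If $n=0$ and $l$ is non-resonant, a rescaling of $q$ is of type $p=z^{2N}+c_0$.
\end{lemma}

\begin{proof}
We use the following remark twice. Let $\varphi=o(e^\theta)$ be holomorphic in a right half-strip slightly wider than $|\vartheta|\leq b/2$, where $b\leq\pi$. Suppose that $\varphi(\theta+ib/2)-\varphi(\theta-ib/2)=O(e^{-s\theta})$ with $0<s<2\pi/b$. Then $\varphi=\text{const}+O(e^{-s\theta})$. Indeed, in the variable $u=e^{-2\pi\theta/b}$ the function has a jump $O(|u|^{sb/2\pi})$ across the negative axis. The Cauchy integral of this jump is a constant plus $O(|u|^{sb/2\pi})$. After subtracting it we have a single-valued function which is $o(1/u)$, hence regular at $u=0$.

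Put $h=\lambda^{-2l}q_-/q_+$ and $\theta^\pm=\theta\pm i\pi/2N$. By (\ref{QQ}) and (\ref{qper}),
\[
h(\theta^-)/h(\theta^+)=1+\text{const}/\big(q_-(\theta^+)q_+(\theta^-)\big)=1+O(e^{-c|\lambda|})
\]
in closed substrips of $|\vartheta|<\pi/2$, because $w_*\cos(\pi/2N)<0$. So for some integer $n$ the remark applies to $\ln h-2Nn\theta$, with $b=\pi/N$ and $s=1/2$. It gives $h=C\lambda^{2Nn}(1+O(\lambda^{-1/2}))$, and the difference relation extends this to $|\vartheta|<\tau/2$.

Now let $n=0$ and $r=\ln(\lambda^le^{w_*\lambda}q_+)$. Since $\cos\pi l\neq0$, (\ref{QQ}) becomes
\[
r(\theta+i\pi/2)+r(\theta-i\pi/2)=2r_\infty+O(\lambda^{-1/2})\,,\qquad |\vartheta|<\pi/2N\,,
\]
with $r_\infty$ constant. Apply the remark to $e^{-\theta}(r-r_\infty)=o(1)$, with $b=\pi$ and $s=3/2$, and extend as before. We obtain $q_\pm=C_\pm\lambda^{\mp l}e^{-w_*\lambda}(1+O(\lambda^{-1/2}))$ in $|\vartheta|<\tau/2$, with $C_+C_-=-1/\cos\pi l$. The same holds for $q^0$. A rescaling makes the constants agree, and (\ref{qper}) then gives (\ref{type}) for all $\vartheta\notin\tau/2+\tau\Z$.
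\end{proof}

In \cite{FR} it is assumed that $\ln Q_\pm(\theta+i\tau/2)=-2w_*\cosh\theta+O(1)$ at both extremities of the strip. This forces $n=0$ for $q$ and for $\tilde q$. Hence, for one modulus and $N>1$, Theorem \ref{T1} applies to every solution of the functional relations and asymptotics of \cite{FR} which obeys the growth bound.

\subsection{The Wronskians}

The key point is that the $QQ$-system transfers the condition (\ref{type}) to all the $W_{ab}$, although $W_{ab}$ may be exponentially smaller than $|q_a||q_b|$.

\begin{lemma}\label{L2}
Let $q$ be of type $p$. Suppose that $z$ is joined to the ends $a$ and $b$ by two paths, each progressive for all $\vartheta$ in an open interval $I$. Then
\be
|W_{ab}-W^0_{ab}|\leq C|\lambda|^{-\delta}\,\big|e^{-\lambda(w_a(z)+w_b(z))}\big|\,,\qquad|\lambda|\geq1\,. \label{West}
\ee
The bound is uniform for $\vartheta$ in compact subsets of $I$, and uniform in $z$ while $w_a(z)+w_b(z)$ stays bounded.
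\end{lemma}

\begin{proof}
We may assume $a<b$. First fix $\vartheta$ outside a countable set, so that (G2) holds and (\ref{type}) holds for every $q_k$. Summing the differences of $q_{j,-}/q_{j,+}$ by means of (\ref{Wk}) gives
\be
W_{ab}=\sum_{j=a}^{b-1}2(-1)^j\,\frac{q_{a,+}\,q_{b,+}}{q_{j,+}\,q_{j+1,+}}\,, \label{sum}
\ee
and the same formula holds for $W_{ab}^0$.

Call {\it length} of a path the integral of $|\re(e^{i\vartheta}dw)|$. In an end $k$ we regularise it by subtracting $\re(e^{i\vartheta}w_k)$ at the cut-off. Let $\ell_k$ be the infimum of the lengths of paths from the origin to the end $k$, and $\ell_{ab}$ the infimum for paths from the end $a$ to the end $b$.

For a path of length $\ell$ from a point to the end $k$, the Gronwall bound gives $\|\chi_k\|\leq Ce^{|\lambda|\ell}$ at that point. By (\ref{LG}) this rate is attained when the path is progressive. So progressive paths have minimal length. Letting the point tend to the origin we get $\ell_k=-\re(e^{i\vartheta}w_k(0))$. Also $\ell_{j,j+1}\geq0$, since $\|\chi_j\|\|\chi_{j+1}\|\geq2$ everywhere.

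If $a<j<b$, a path in $\Sigma$ from the end $a$ to the end $b$ crosses every path from the origin to the end $j$. Cutting both at a crossing and reconnecting them in the two other ways gives
\[
\ell_{ab}+\ell_j\geq\ell_{aj}+\ell_b\,,\qquad\ell_{ab}+\ell_j\geq\ell_a+\ell_{jb}\,.
\]
So $\ell_{ab}-\ell_a-\ell_b$ does not increase when the interval $[a,b]$ is shrunk. Shrinking it to $[j,j+1]$ we find
\[
\ell_a+\ell_b-\ell_j-\ell_{j+1}\leq\ell_{ab}\,,\qquad a\leq j<b\,.
\]
By (\ref{bessel}), each term of (\ref{sum}) for $q^0$ is therefore $O(e^{|\lambda|\ell_{ab}})$. By (\ref{type}) it changes by a relative amount $O(\lambda^{-\delta})$ when $q^0$ is replaced by $q$. The two given paths together join the ends $a$ and $b$, so $e^{|\lambda|\ell_{ab}}\leq|e^{-\lambda(w_a(z)+w_b(z))}|$.

This proves (\ref{West}) on a dense set of rays, with constants independent of $z$. Between two nearby rays we apply the Phragm\'en--Lindel\"of theorem to $\lambda^\delta(W_{ab}-W^0_{ab})e^{\lambda(w_a(z)+w_b(z))}$, which is of exponential type.
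\end{proof}

Let $g(\theta)$ be a unimodular matrix, holomorphic for $\vartheta\in I$ and large $\re\theta$. We call it {\it adapted} at $z$ if some path through $z$, progressive for all $\vartheta\in I$, joins two ends $a,b$ for which
\be
g\,q_a=r_a\,q_a^0\,,\qquad g\,q_b=r_b\,q^0_b\,,\qquad r_a,r_b=1+O(\lambda^{-\delta})\,. \label{adapt}
\ee
Every progressive path between two ends provides such a matrix. Indeed (\ref{LG}) and (\ref{West}) give $W_{ab}/W^0_{ab}=1+O(\lambda^{-\delta})$, so we may take $r_a=1$ and $r_b=W_{ab}/W_{ab}^0$.

If $g$ and $g'$ are both adapted at $z$, then on their common interval, and for small $\mathcal V$,
\be
J=\Phi_0\,g'g^{-1}\Phi_0^{-1}=1+O(\lambda^{-\delta})\,. \label{J}
\ee
To see this, let $a$ be either end of the path of $g$, and $c$ either end of the path of $g'$. Then $\det(J\chi_a,\chi_c)=W_{ac}/(r_ar'_c)$. By Lemma \ref{L2} and (\ref{LG}),
\[
\det\big((J-1)\chi_a,\chi_c\big)=O(\lambda^{-\delta})\,\|\chi_a\|\,\|\chi_c\|\,.
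\]
By (\ref{LG}) the two normalised solutions attached to each path form a uniformly non-degenerate basis, and (\ref{J}) follows.

\subsection{Local frames}\label{frames}

We now glue the matrices $\Phi_0g$. The tool is a quantitative form of the classical gluing lemmas of Cartan and of Malgrange and Sibuya.

\begin{lemma}\label{L3}
Let an open set $\Omega$ of the $t$-plane have a finite open cover $\Omega_i$, with a partition of unity such that $|\bar\partial\rho_i|\leq C/|t|$. Let $G_i$ be holomorphic and unimodular on $\Omega_i$, with $|G_iG_j^{-1}-1|\leq\epsilon\min(|t|,|t|^{-\delta})$ on the overlaps. If $\epsilon$ is small, there is a holomorphic unimodular matrix $G$ on $\Omega$ with $GG_i^{-1}=1+O(\epsilon(1+|t|)^{-\delta})$.
\end{lemma}

\begin{proof}
Put $\mathcal G=\sum\rho_iG_i$ and $\mu=\bar\partial\mathcal G\,\mathcal G^{-1}=\sum\bar\partial\rho_i\,(G_i\mathcal G^{-1}-1)$, extended by zero outside $\Omega$. Then $\mu=O(\epsilon(1+|t|)^{-1-\delta})$. The equation
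\[
Z(t)=1-\frac1\pi\int\frac{Z(s)\mu(s)}{t-s}\,d^2s
\]
is solved by iteration in bounded continuous functions, and $Z=1+O(\epsilon(1+|t|)^{-\delta})$. The matrix $Z\mathcal G$ is holomorphic, and we divide it by the square root of its determinant.
\end{proof}

The construction is holomorphic in parameters. It gives a twisted $G$ when the data are symmetric under $t\to-t$ combined with conjugation by $\sigma^3$.

A {\it frame} on an open set $U\subset\Sigma$ is a twisted unimodular matrix $\Phi_U(z,\lambda)$, holomorphic for $z\in U$ and large $|\lambda|$, such that $\Phi_U(\Phi_0g)^{-1}=1+O(\lambda^{-\delta})$ for every adapted $g$. {\it Every point $z_0\in\Sigma$ has a neighbourhood with a frame.} To prove this we first find, near any given direction $\vartheta_0$, one $g$ which serves a whole disc around $z_0$.

Suppose that $p(z_0)\neq0$. By (G1) there is $\vartheta'$ close to $\vartheta_0$ such that the straight line through $z_0$ with $e^{i\vartheta'}dw$ real joins two ends. The parallel lines through nearby points join the same ends, and they are progressive for $\vartheta$ near $\vartheta_0$. So one $g$ is adapted throughout a disc.

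Suppose that $p(z_0)=0$. Choose $\vartheta'$ close to $\vartheta_0$ so that the three such rays from $z_0$ run into ends $a,b,c$. A neighbourhood of these rays consists of three flat strips. Hence every nearby $z\neq z_0$ lies on a path which joins two of the three ends, avoids $z_0$, and makes an angle at most $\pi/4$ with the strips. This path is progressive for $|\vartheta-\vartheta'|<\pi/4$, and all three pairs of ends occur. Solve
\[
r_ar_b=W_{ab}/W^0_{ab}\,,\qquad r_br_c=W_{bc}/W^0_{bc}\,,\qquad r_ar_c=W_{ac}/W^0_{ac}
\]
with $r_a,r_b,r_c=1+O(\lambda^{-\delta})$, and define $g$ by (\ref{adapt}). Then also $gq_c=r_cq^0_c$, because the two sides have the same determinants with $gq_a$ and $gq_b$. So $g$ is adapted throughout a punctured disc. For two such matrices (\ref{J}) holds uniformly on a circle around $z_0$. Since $J$ is holomorphic in $z$, the maximum principle gives (\ref{J}) inside the circle too, in the ordinary matrix norm.

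In both cases finitely many intervals cover $[0,\pi]$. If $g$ is adapted on $I$, then $\sigma^3g(\theta-i\pi)\sigma^3$ is adapted on $I+\pi$. This gives a symmetric cover of $|\lambda|>R$ by sectors. For large $R$, Lemma \ref{L3} with $G_i=\Phi_0g_i$ and $t=\lambda/R$ produces the frame.

The ratio of two frames is single-valued in $\lambda$ and tends to $1$. Also, $g$ does not depend on $z$, so $\partial_z\Phi_U\Phi_U^{-1}-\mathcal A_0$ is single-valued and $O(\lambda^{1-\delta})$. Therefore
\be
\Phi_U\Phi_{U'}^{-1}=1+O(\lambda^{-1})\,,\qquad\partial_z\Phi_U\,\Phi_U^{-1}-\mathcal A_0=O(1)\,, \label{frameprop}
\ee
and both left-hand sides are twisted and holomorphic at $\lambda=\infty$.

Near the origin we can do more. {\it For small $z$ of bounded argument there is a frame $\Phi^+$ which is entire in $\lambda$, and}
\be
\Phi^+\Phi_0^{-1}\to1\quad\text{\it as }z\to0\,,\ \text{\it locally uniformly in }t=\lambda z\,. \label{small}
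\ee
An entire frame is unique by Liouville's theorem, so we may work with $\arg z$ near a given value. Choose $\vartheta'$ close to $\vartheta_0$ so that the rays from the origin with $e^{i\vartheta'}dw$ real all run into ends, and none starts in the given direction. Two consecutive rays, with ends $a$ and $b$, enclose this direction and form a straight line. The parallel through $z$ joins $a$ to $b$ and has $\mathcal V=O(1/t)$. So the corresponding matrices $g$ satisfy (\ref{J}) for $|t|>R$, uniformly as $z\to0$.

The vectors $e^{\lambda w_k(0)}\lambda^{l\sigma^3}q^0_k$, $k=a,b$, are bounded by (\ref{bessel}), and the modulus of their determinant tends to $2$. By (\ref{type}) and Phragm\'en--Lindel\"of they change by $O(\lambda^{-\delta})$ when $q^0$ is replaced by $q$. Hence $\lambda^{l\sigma^3}g\lambda^{-l\sigma^3}=1+O(\lambda^{-\delta})$. Since $\Phi_0\lambda^{-l\sigma^3}$ has a limit at fixed $t$, we get $\Phi_0g\Phi_0^{-1}=1+O(|z|^\delta)$ on compact sets of $t\neq0$. We may thus add to the cover the disc $|t|<2R$, carrying the matrix $\Phi_0$. Lemma \ref{L3} with $\epsilon=O(|z|^\delta)$ gives $\Phi^+$ and (\ref{small}).

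\subsection{The Lax pair and its boundary behaviour}\label{glob}

The frames $\tilde\Phi_U$ of $\tilde q$ give frames at $\lambda=0$,
\[
\bar\Phi_U(\bar z,\lambda)=\sigma^1\,\tilde\Phi_U(\bar z,1/\lambda)\,\kappa^{-\sigma^3}\sigma^1\,,\qquad
\partial_{\bar z}\bar\Phi_U\,\bar\Phi_U^{-1}=\lambda^{-1}(\sigma^-+\bar p\,\sigma^+)+O(1)\,.
\]
We look for a matrix $\Phi(z,\bar z,\lambda)$, holomorphic in $\lambda\in\C^*$, such that
\be
\Phi\,\Phi_U^{-1}\to1\ \text{ as }\lambda\to\infty\,,\qquad\Phi\,\bar\Phi_{U'}^{-1}\ \text{ is bounded as }\lambda\to0\,. \label{RH}
\ee
By (\ref{frameprop}) this problem does not depend on the choice of frames. By Liouville's theorem a solution is unimodular and unique, hence twisted. The value of $\Phi\bar\Phi_{U'}^{-1}$ at $\lambda=0$ is then diagonal, and we call it $e^{-\eta\sigma^3}$.

{\it Small $z$ and $\bar z$.} By (\ref{small}) and twisting, the diagonal entries of $\Phi^+z^{l\sigma^3}$ tend to $1$ at fixed $\lambda$, and the other entries are $O(\lambda z)$. Since $|\re l|<1/2$, the matrix $G_1=z^{l\sigma^3}\Phi^+$ tends to $1$ locally uniformly in $\lambda$. In the same way $G_2=\kappa^{-\sigma^3}\bar z^{-l\sigma^3}\bar\Phi^+\to1$ on $\C^*$. Apply Lemma \ref{L3} to $G_1$ on $|\lambda|>1/2$ and $G_2$ on $0<|\lambda|<2$. Then $\Phi=z^{-l\sigma^3}G$ solves (\ref{RH}) and has property (i).

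{\it All $z$ and $\bar z$.} We use Birkhoff's theorem with parameters \cite[\S I.5]{Sa}, in the following form.

\medskip\noindent
(B) {\it Consider a holomorphic family of vector bundles on $\PP^1$ over a connected manifold, with a holomorphic choice of basis in the fibres over $\infty$. If one member is trivial, the non-trivial members lie over a hypersurface, possibly empty. Off this hypersurface the basis extends uniquely to a basis of global sections, which depends holomorphically on the parameters and is meromorphic along the hypersurface.}

\medskip
Our frames define such a family over $\Sigma\times\Sigma$: the bundle is trivial on $\C^*$, and the rows of $\Phi_U$ and $\bar\Phi_{U'}$ are local bases at $\infty$ and at $0$. Problem (\ref{RH}) asks for the basis of global sections, and we have just solved it near the origin. Hence $\Phi$ and $e^\eta$ exist and are meromorphic on all of $\Sigma\times\Sigma$.

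The matrix $\partial_z\Phi\,\Phi^{-1}$ is holomorphic on $\C^*$. It equals $\lambda(\sigma^++p\sigma^-)+O(1)$ at infinity and tends to $-\partial_z\eta\,\sigma^3$ at zero. Likewise $\partial_{\bar z}\Phi\,\Phi^{-1}$ vanishes at infinity, and at zero it has a simple pole with residue $e^{-\eta\sigma^3}(\sigma^-+\bar p\sigma^+)e^{\eta\sigma^3}$. Liouville's theorem gives (\ref{lax}), and so (\ref{mshg}).

{\it Large $z$, with $\bar z=z^*$.} Put $\xi=\lambda w+\bar w/\lambda$ and
\[
e_k=e^{-(-1)^k\xi}\binom{1}{-(-1)^k}\,,\qquad G_k=(e_k,e_{k+1})\,(q_k,q_{k+1})^{-1}.
\]
We use $G_k$ on a slight enlargement $\Omega_k$ of the sector $k\pi<\vartheta+(N+1)\arg z<(k+1)\pi$. As $G_{k+1}(\theta+i\pi)=\sigma^3G_k(\theta)\sigma^3$, this is a symmetric cover of $\C^*$ by two sets.

By (\ref{Wk}), $G_kG_{k-1}^{-1}$ fixes $e_k$ and sends $e_{k-1}$ to $e_{k-1}-T_ke_k$. This is the $T\psi$ relation of \cite{FR}, so in this region we are solving their Marchenko-like problem. Since $|T_k|\leq Ce^{C(|\lambda|+1/|\lambda|)}$, the ratio is $1+O(e^{-c|w|(|\lambda|+1/|\lambda|)})$ on the overlaps. Lemma \ref{L3} gives $G$ on $\C^*$ with $X=GG_k^{-1}=1+O(e^{-c|w|})$. This $X$ tends to $1$ at $\lambda=\infty$ and to a limit $X(0)$ at $\lambda=0$.

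Lines of the $w$-plane through the point $w$ join the ends $k$ and $k+1$, so the matrix
\be
g_k=(q^0_k,q^0_{k+1})\,(q_k,q_{k+1})^{-1} \label{gk}
\ee
is adapted near every direction of $\Omega_k$. For $\Phi=p^{-\sigma^3/4}G$ we have, by (\ref{LG}),
\[
\Phi\,(\Phi_0g_k)^{-1}=p^{-\sigma^3/4}X\,(e_k,e_{k+1})(\chi_k,\chi_{k+1})^{-1}\to1\quad\text{as }\lambda\to\infty\,.
\]
The same computation for $\tilde q$ gives $\Phi\bar\Phi_{U'}^{-1}\to p^{-\sigma^3/4}X(0)\,\bar p^{-\sigma^3/4}$ as $\lambda\to0$. So this $\Phi$ is the solution of (\ref{RH}), and $\Phi q=p^{-\sigma^3/4}Xe_0$. This proves (ii) and completes the proof of Theorem \ref{T1}.

\section{The conformal case and the monster potentials}

Let $N>1$, $\omega=e^{i\pi/(N+1)}$ and $c_0=1$. The $QQ$-system of quantum KdV \cite{BLZ2} concerns two entire functions with $A_\pm(0)=1$ and
\be
\omega^{\nu}A_+(\omega E)A_-(\omega^{-1}E)-\omega^{-\nu}A_+(\omega^{-1}E)A_-(\omega E)=\omega^\nu-\omega^{-\nu}\neq0\,. \label{QW}
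\ee
It is supplemented by the leading asymptotics
\be
\ln A_\pm(E)=-w_*\,(-E)^{\frac{N+1}{2N}}(1+o(1))\quad\text{in closed subsectors of }|\arg(-E)|<\pi\,, \label{Aasy}
\ee
where the value of $w_*$ only fixes the scale of $E$. Equation (\ref{QW}) depends on $\nu\in\C$ only modulo $N+1$.

On the other side, for non-resonant $l$, equation (\ref{monster}) has Frobenius solutions $\phi_+$ and $\phi_-$. They are $x^{-l}$ and $x^{l+1}$ times power series in $Ex^2$ and $x^{2N+2}$ with constant term $1$. The spectral determinants $D_\pm(E)$ are defined by
\[
\psi=D_+\phi_++D_-\phi_-\,,\qquad\psi\sim x^{-N/2}e^{-x^{N+1}/(N+1)}\quad(x\to+\infty)\,.
\]

\begin{theorem}\label{T2}
Let $A_\pm$ be entire functions of finite order with $A_\pm(0)=1$ which satisfy {\rm (\ref{QW})} and {\rm (\ref{Aasy})}. Then $A_-/A_+\sim C(-E)^{l+1/2}$ as $E\to-\infty$, with $C\neq0$ and $l+\frac12\in\nu+(N+1)\Z$. If this $l$ is non-resonant, there is exactly one monster potential {\rm (\ref{monster})} with this $l$ for which $D_\pm(E)/D_\pm(0)=A_\pm(E)$.
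\end{theorem}

To start the proof take any $l$ with $l+\frac12\in\nu+(N+1)\Z$, and set
\[
x=\lambda^{\frac1{N+1}}z\,,\qquad E=-\lambda^{\frac{2N}{N+1}}\,,\qquad\gamma=\frac{l-N/2}{N+1}\,,\qquad q_\pm=b_\pm\lambda^{\mp\gamma}A_\pm(E)\,,
\]
where $b_+b_-\sin\frac{\pi(l+1/2)}{N+1}=-1$. Then (\ref{QW}) becomes (\ref{QQ}), and (\ref{qper}) holds. Finite order, (\ref{Aasy}) and Phragm\'en--Lindel\"of give $q=O(e^{C|\lambda|})$. Lemma \ref{L1} yields $A_-/A_+\sim C(-E)^{l+1/2+(N+1)n}$, which is the first assertion. Replace $l$ by $l+(N+1)n$. Then $n=0$, and $q$ is of type $p=z^{2N}+1$ for suitable $b_\pm$.

The first component of a solution of (\ref{ref}) solves (\ref{monster}) with $\mathcal P=1$. So $q^0$ has the same form, $q^0_\pm=b^0_\pm\lambda^{\mp\gamma}A^0_\pm(E)$, with $b^0_+b^0_-=b_+b_-$.

\subsection{A frame at infinity}

{\it For large $z$ of bounded argument there is again a frame $\Phi^+$ which is entire in $\lambda$.} We now use the variable $t=\lambda z^{N+1}$, so that $|E|=|t|^{2N/(N+1)}|z|^{-2N}$. On the part $|t|>R$ of $\Omega_k$ we take $\Phi_0g_k$, with $g_k$ as in (\ref{gk}). On $|t|<2R$ we take $\Phi_0d$, with $d=\diag(b^0_+/b_+,b^0_-/b_-)$.

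The matrix $\Phi_0g_kg_{k-1}^{-1}\Phi_0^{-1}$ fixes $\chi_k$ and adds $(T^0_k-T_k)\chi_k$ to $\chi_{k-1}$. The function $T_k-T_k^0$ is entire in $E$ and vanishes at $E=0$, so it is $O(|E|e^{C|\lambda|})$. By (\ref{LG}), with $\mathcal V=O(1/t)$, the ratio on the overlap of two sectors is $1+O(|z|^{-2N}e^{-c|t|})$.

Next, $\lambda^{\gamma\sigma^3}g_k\lambda^{-\gamma\sigma^3}$ is entire in $E$ and equals $d$ at $E=0$. The Frobenius series shows that $z^{N\sigma^3/2}\Phi_0\lambda^{-\gamma\sigma^3}$ stays bounded as $z\to\infty$, locally uniformly in $t\neq0$. So the ratio on $R<|t|<2R$ is $1+O(|z|^{-2N})$.

Lemma \ref{L3}, applied in the gauge $p^{\sigma^3/4}$, gives $\Phi^+$. It also shows that $z^{N\sigma^3/2}\Phi^+\lambda^{-\gamma\sigma^3}$ stays bounded in the same sense, and that
\be
\|\Phi^+q-\chi_0\|=o(\|\chi_0\|)\quad\text{as }z\to+\infty\text{ at fixed }\lambda>0\,. \label{jost}
\ee

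\subsection{A bundle on the projective plane}

Introduce the coordinates
\[
\zeta=\lambda^2z^2=-Ex^2\,,\qquad y=\lambda^2z^{2N+2}=x^{2N+2}
\]
on $\C^2\subset\PP^2$. The line at infinity $L$ has coordinate $y/\zeta=z^{2N}$. Away from its two points $z=0$ and $z=\infty$, it has local equation $\lambda^{-2}=0$. The pair $(\zeta,y)$ determines $(z,\lambda)$ up to $\lambda\to-\lambda$ and $(z,\lambda)\to(e^{i\pi/N}z,e^{-i\pi/N}\lambda)$. To each frame we associate
\[
F_U=S\,\Phi_U\,z^{l\sigma^3}S^{-1}\,,\qquad S=\diag(1,\lambda z)\,,
\]
which is even in $\lambda$. The matrix $F_0$ obtained in this way from $\Phi_0$ is entire in $(\zeta,y)$, and the first row of $F_0(0,0)$ is $(1,\frac1{2l+1})$.

The second symmetry maps progressive paths to progressive paths and shifts the ends by one. Since both $q$ and $q^0$ obey (\ref{qper}), it conjugates adapted matrices by $e^{i\pi l\sigma^3/N}$. Hence it preserves the class of matrices $F_U$. By uniqueness, the two $F_U$ built from $\Phi^+$ are single-valued for small and for large $y/\zeta$ respectively. They are locally bounded as $y\to0$ and as $\zeta\to0$, so they extend holomorphically across these axes. By (\ref{small}), the first of them equals $F_0$ on $y=0$.

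Every point of $L$ thus has a neighbourhood with a unimodular $F_U$, holomorphic off $L$. Conjugation by $S$ multiplies the lower left entry by $\lambda z$ and divides the upper right entry by $\lambda z$. So (\ref{frameprop}) and twisting show that {\it $F_UF_{U'}^{-1}$ is holomorphic across $L$ and lower unipotent on $L$}. Taking the rows of the $F_U$ as local bases, we extend the trivial bundle on $\C^2$ to a holomorphic bundle $\mathcal E$ on $\PP^2$. Since $H^1(\PP^1,\mathcal O)=0$, the restriction of $\mathcal E$ to $L$ is trivialised by lower unipotent matrices.

The derivative $x\partial_x$ at fixed $E$ is the vector field $v=2\zeta\partial_\zeta+(2N+2)y\partial_y$, which is holomorphic on $\PP^2$. Let $\Lambda=\diag(-l,l+1)$. For a matrix $F(\zeta,y)$ define $B[F]$ by $x\partial_x(Fx^\Lambda)=B[F]\,Fx^\Lambda$. Then
\[
B_0=B[F_0]=\begin{pmatrix}-l&1\\ \zeta+y&l+1\end{pmatrix},\qquad
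B[F_U]-B_0=z\,S\left(\partial_z\Phi_U\Phi_U^{-1}-\mathcal A_0\right)S^{-1}.
\]
By (\ref{frameprop}), {\it $B[F_U]-B_0$ is holomorphic across $L$ and lower triangular on $L$}. At the two points $z=0,\infty$ this follows from Hartogs' theorem.

\subsection{The potential}

The lines $y=\text{const}$, $y\in\PP^1$, form the pencil through the point $z=0$ of $L$, and the member $y=\infty$ is $L$ itself. The frame $\Phi^+$ fixes a basis of $\mathcal E$ at the base point. The bundle is trivial on $L$, and it is trivialised on $y=0$ by $F_0(\zeta,0)$. By (B) it is non-trivial on only finitely many lines of the pencil.

We obtain a unimodular matrix $F(\zeta,y)$, entire in $\zeta$ and meromorphic in $y$, with $F(\zeta,0)=F_0(\zeta,0)$. The matrices $H=FF_U^{-1}$ have two properties. At fixed regular $y$ we have $H=1+H_1(y)/\zeta+\dots$ as $\zeta\to\infty$. Near every point of $L$ other than the base point, $H$ is holomorphic, and it is lower unipotent on $L$.

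Now write
\be
B[F]-B_0=(vH)H^{-1}+H\big(B[F_U]-B_0\big)H^{-1}+\big(HB_0H^{-1}-B_0\big)\,. \label{BF}
\ee
Let $\zeta\to\infty$ at fixed $y$. The first term tends to $0$, the second to a lower triangular matrix, and the third to $[H_1,\sigma^-]$, which is lower triangular as well. The left-hand side is traceless and entire in $\zeta$, so
\[
B[F]-B_0=\begin{pmatrix}\alpha(y)&0\\ \beta(y)&-\alpha(y)\end{pmatrix},
\]
with $\alpha,\beta$ meromorphic and $\alpha(0)=\beta(0)=0$.

Next let $y\to\infty$ at fixed $y/\zeta$. The first two terms of (\ref{BF}) are bounded. So is the third, because $H\sigma^-H^{-1}-\sigma^-$ vanishes on $L$. Hence {\it $\alpha$ and $\beta$ are rational and bounded at infinity}.

Eliminating the second row, we find that the first row of $Fx^\Lambda$ solves $-\psi''+V\psi=E\psi$ with
\[
V=x^{2N}+\frac{u(y)}{x^2}\,,\qquad u=(l-\alpha)(l+1-\alpha)+\beta+v\alpha\,.
\]
The function $u$ is rational and bounded at infinity, and $u(0)=l(l+1)$. The two entries of this row are $\phi_+$ and $\phi_-/(2l+1)$, and they are meromorphic in $x$ for every $E$.

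By \cite[Prop.~3.3]{DG}, if all solutions are meromorphic at a pole $x_j$ of $V$ for every $E$, then $V=d_j(d_j+1)/(x-x_j)^2+O(1)$ with $d_j$ a positive integer. Take $\mathcal P=\prod_j(y-y_j)^{d_j(d_j+1)/2}$, where the $y_j$ are the poles of $u$. The difference between $V$ and the expression in (\ref{monster}), multiplied by $x^2$, is then a rational function of $y$. It has no poles, is bounded at infinity and vanishes at $y=0$, so it is zero. Thus $V$ is a monster potential.

To identify its determinants, let $\psi$ be the first component of
\[
Fx^\Lambda\binom{b_+A_+}{b_-A_-}=\lambda^{-\frac{N}{2N+2}}\,H\,S\,\Phi^+q\,,
\]
where we use the frame at $z=\infty$. For fixed $E<0$ and $x\to+\infty$ we approach that point of $L$, so the first row of $H$ is $(1,0)+O(1/y)$. By (\ref{jost}), the second component of $S\Phi^+q$ is $O(y^{1/2})$ times the first. Hence $\psi\sim x^{-N/2}e^{-x^{N+1}/(N+1)}$. It follows that $D_+=b_+A_+$ and $D_-=b_-A_-/(2l+1)$ for $E<0$, and so for all $E$.

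For uniqueness we adapt Bennewitz's proof of the Borg--Marchenko theorem \cite{Be}. Let two monster potentials have the same $l$ and the same $A_\pm$. Work on a ray close to the positive $x$-axis which avoids their poles, and let $\varkappa=\sqrt{-E}\to\infty$ in a narrow sector around the positive axis. Since $u$ is bounded on the ray, the Liouville--Green error is $O(1/\varkappa x)$. Since $u(0)=l(l+1)$, the Bessel limit of section \ref{wkb} is the same for both potentials. Their determinants thus have the same leading asymptotics and, being proportional, coincide.

The same estimates give $\psi/D_+=O(\varkappa^le^{-\varkappa x})$ and $\phi_-=O(\varkappa^{-l-1}e^{\varkappa x})$ at fixed $x$. Therefore
\[
\phi_+^{(1)}\phi_-^{(2)}-\phi_+^{(2)}\phi_-^{(1)}=\big(\psi^{(1)}\phi_-^{(2)}-\psi^{(2)}\phi_-^{(1)}\big)/D_+=O(1/\varkappa)
\]
in the sector. The left-hand side is entire in $E$ of order at most $1/2$, so it vanishes by Phragm\'en--Lindel\"of. Differentiating $\phi_+^{(1)}/\phi_-^{(1)}=\phi_+^{(2)}/\phi_-^{(2)}$ in $x$ gives $(\phi_-^{(1)})^2=(\phi_-^{(2)})^2$, and the two potentials are equal. This proves Theorem \ref{T2}.

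\section{Concluding remarks and open problems}

The $QQ$-system and the leading asymptotics determine the differential equation. In the massive case the Fredholm series of \cite{LZ,FR} describes the large $z$ part of a global meromorphic solution, and the behaviour at the origin assumed in \cite{FR} is a consequence of the functional relations. In the conformal case the form (\ref{monster}) is itself derived, and the poles of the potential lie on the jumping lines of $\mathcal E$.

The lines through the origin of $\C^2$ are the lines $z=\text{const}$. On them $\mathcal E$ gives the frames $\Phi^+$, and hence operators of the kind studied in \cite{MMR}. That the two kinds of operator come from two pencils for one bundle suggests a way to the conjecture of \cite{MMR} that they have the same $Q$-functions.

Some questions are not settled here. We take a solution of the $QQ$-system as given. We do not count the solutions, construct the second $Q$-function from the Bethe equations for the first, or prove that the solutions are eigenvalues of the quantum operators. With several moduli, (\ref{type}) is a hypothesis: we have reduced it to the leading exponential only for one modulus. Resonant $l$, multiple zeros of $p$ and the conformal case with $N<1$ are not treated.

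\begin{thebibliography}{99}
\bibitem{DT} P. Dorey, R. Tateo, J. Phys. A {\bf 32} (1999) L419.
\bibitem{BLZ1} V. Bazhanov, S. Lukyanov, A. Zamolodchikov, J. Stat. Phys. {\bf 102} (2001) 567.
\bibitem{BLZ2} V. Bazhanov, S. Lukyanov, A. Zamolodchikov, {\it Higher-level eigenvalues of Q-operators and Schr\"odinger equation}, Adv. Theor. Math. Phys. {\bf 7} (2003) 711.
\bibitem{GMN} D. Gaiotto, G. Moore, A. Neitzke, {\it Wall-crossing, Hitchin systems, and the WKB approximation}, arXiv:0907.3987.
\bibitem{LZ} S. Lukyanov, A. Zamolodchikov, {\it Quantum sine(h)-Gordon model and classical integrable equations}, arXiv:1003.5333.
\bibitem{FR26} D. Fioravanti, M. Rossi, {\it From classical Lax ODEs to quantum integrable theories: the moduli}, arXiv:2605.18695.
\bibitem{FR} D. Fioravanti, M. Rossi, {\it On the origin of the correspondence between classical and quantum integrable theories}, arXiv:2106.07600.
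\bibitem{BL} V. Bazhanov, S. Lukyanov, {\it Integrable structure of quantum field theory: classical flat connections versus quantum stationary states}, arXiv:1310.4390.
\bibitem{CM} R. Conti, D. Masoero, {\it Counting monster potentials}, arXiv:2009.14638; {\it On solutions of the Bethe Ansatz for the quantum KdV model}, arXiv:2112.14625.
\bibitem{MR} D. Masoero, G. Ruzza, {\it ODE/IM correspondence at the free-fermion point}, arXiv:2605.24563.
\bibitem{Kr} I. Krichever, Soviet Math. Dokl. {\bf 22} (1980) 79.
\bibitem{DPW} J. Dorfmeister, F. Pedit, H. Wu, Comm. Anal. Geom. {\bf 6} (1998) 633.
\bibitem{Ol} F. Olver, {\it Asymptotics and Special Functions}, Academic Press, 1974.
\bibitem{BH} M. Bridson, A. Haefliger, {\it Metric Spaces of Non-Positive Curvature}, Springer, 1999.
\bibitem{Fe} M. Fedoryuk, {\it Asymptotic Analysis}, Springer, 1993.
\bibitem{Sa} C. Sabbah, {\it Isomonodromic Deformations and Frobenius Manifolds}, Springer, 2007.
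\bibitem{DG} J. Duistermaat, F. Gr\"unbaum, Commun. Math. Phys. {\bf 103} (1986) 177.
\bibitem{Be} C. Bennewitz, Commun. Math. Phys. {\bf 218} (2001) 131.
\bibitem{MMR} D. Masoero, E. Mukhin, A. Raimondo, {\it $Q$-functions for lambda opers}, arXiv:2312.08842.
\end{thebibliography}

\end{document}
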